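\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Nb}{\mathcal N}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}

\numberwithin{equation}{section}

\begin{document}

\title{Sharp isoperimetric control of the Steklov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$. Among bounded domains $\Omega$ of Euclidean space, hyperbolic
space or a hemisphere of dimension $n+1$, the supremum of the normalized
Steklov eigenvalue $\bar\sigma_k(\Omega)=\sigma_k(\Omega)|\partial\Omega|^{1/n}$
is comparable to $k^{\alpha_n}$, where
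$\alpha_n=\frac1n+\frac{n-1}{n^2(n+1)}$. This lowers the exponent $2/(n+1)$ of
Colbois, El Soufi and Girouard, and shows that the exponent $1/n$ of Weyl's
law cannot be reached. In Euclidean space we also find, up to dimensional
constants, the supremum for each prescribed isoperimetric ratio. In a complete
non-compact manifold with non-negative Ricci curvature, every bounded domain
satisfies $\bar\sigma_k(\Omega)\le C_nk^{(2n-1)/n^2}$, and this exponent is
also optimal. These results rest on an upper bound of Weyl type, valid for
arbitrary domains, in which the area of the boundary is replaced by the least
area needed to enclose the domain.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how fast the normalized Steklov eigenvalues of a domain
can grow with their index. Throughout, $N$ is a complete connected Riemannian
manifold of dimension $n+1\ge3$. A \emph{domain} is a bounded connected open
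set $\Omega\subset N$ whose boundary $\Sigma$ is smooth and non-empty. Its
Steklov eigenvalues are the eigenvalues of the Dirichlet-to-Neumann map, that
is, the numbers $\sigma$ for which the problem
$$\Delta f=0\ \text{ in }\Omega,\qquad \partial_\nu f=\sigma f\ \text{ on }\Sigma$$
has a non-zero solution. We number them as in~\cite{CEG},
$$0=\sigma_1(\Omega)<\sigma_2(\Omega)\le\sigma_3(\Omega)\le\cdots,$$
and we always take $k\ge2$. Vertical bars denote volume, except for boundaries
and their subsets, where they denote $n$-dimensional Hausdorff measure. We
write $c_n,C_n$ for positive constants depending only on $n$.

\subsection{Optimization}
The normalized eigenvalues and the isoperimetric ratio,
$$\bar\sigma_k(\Omega)=\sigma_k(\Omega)|\Sigma|^{1/n},\qquad
I(\Omega)=\frac{|\Sigma|}{|\Omega|^{n/(n+1)}},$$
are unchanged by scaling. Colbois, El Soufi and Girouard
\cite[Theorems 1.3 and 3.4]{CEG} proved that
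\begin{equation}\label{eq:CEG}
\bar\sigma_k(\Omega)\le C_n\,I(\Omega)^{-\frac{n-1}{n}}\,k^{\frac2{n+1}}
\end{equation}
when $N$ is conformal to a complete manifold with non-negative Ricci
curvature, and also when $N=\mathbb H^{n+1}$. In $\R^{n+1}$, in
$\mathbb H^{n+1}$ and in a hemisphere, the isoperimetric inequality then gives
\begin{equation}\label{eq:CEG2}
\bar\sigma_k(\Omega)\le C_n\,k^{\frac2{n+1}}.
\end{equation}
For each fixed domain, however, Weyl's law says that $\bar\sigma_k(\Omega)$
grows like $k^{1/n}$. Two questions were left open in the introduction
of~\cite{CEG}. The first is also \cite[Open Problem 5]{GP}.

\begin{question}\label{q1}
Does \eqref{eq:CEG2} hold with the exponent $1/n$?
\end{question}

\begin{question}\label{q2}
If $N$ has non-negative Ricci curvature, is $\bar\sigma_k(\Omega)$ bounded in
terms of $n$ and $k$ alone?
\end{question}

For surfaces the two exponents coincide, and the best constant for planar
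domains is known~\cite{GKL}. In higher dimension, Hassannezhad~\cite{Has}
extended \eqref{eq:CEG} to conformal classes with a lower Ricci bound.
Girouard and Lagac\'e~\cite{GL} showed that none of the exponents in
\eqref{eq:CEG} can be changed, and that Question~\ref{q2} has a negative answer
on closed manifolds. Bounds with the exponent $1/n$ are known if one lets them
depend on the small-scale geometry of $\Sigma$; see~\cite{PS,CG}. For sharp
constants for the lowest eigenvalues under other normalizations,
see~\cite{Brock,Vin}, and for a survey see~\cite{CGGS}. To our knowledge,
\eqref{eq:CEG2} has remained the best uniform estimate. It is the one used in
the recent paper~\cite{GW}.

\medskip
Our main result is Theorem~\ref{thm:main}. Here are its principal
consequences.

\subsubsection*{Domains in space forms}
The answer to Question~\ref{q1} is negative, and yet \eqref{eq:CEG2} is not
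optimal. Put
$$\alpha_n=\frac1n+\frac{n-1}{n^2(n+1)}=\frac2{n+1}-\frac{(n-1)^2}{n^2(n+1)}.$$

\begin{thm}\label{thm:exponent}
Let $\Omega$ range over the domains of $\R^{n+1}$, of $\mathbb H^{n+1}$, or of
a hemisphere of $\mathbb S^{n+1}$. Then, for every $k\ge2$,
$$c_n\,k^{\alpha_n}\le\sup_\Omega\bar\sigma_k(\Omega)\le C_n\,k^{\alpha_n}.$$
\end{thm}

In $\R^3$ the correct exponent is thus $7/12$, whereas Weyl's law suggests
$1/2$ and \eqref{eq:CEG2} gives $2/3$. Behind this lies the optimal form of
\eqref{eq:CEG}.

\begin{thm}\label{thm:profile}
Each domain as in Theorem~\ref{thm:exponent} satisfies, with $I=I(\Omega)$,
\begin{equation}\label{eq:profile}
\bar\sigma_k(\Omega)\le C_n\min\Big\{I^{\frac1n}k^{\frac1n},\
I^{-\frac{n-1}n}k^{\frac2{n+1}}\Big\}.
\end{equation}
Conversely, for every $k\ge2$ and every number $I$ larger than the
isoperimetric ratio of a Euclidean ball, there is a domain
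$\Omega\subset\R^{n+1}$ with $I(\Omega)=I$ for which the reverse inequality
holds, with $c_n$ in place of $C_n$.
\end{thm}

The first term of the minimum is the new one. It improves on \eqref{eq:CEG}
when $I<k^{(n-1)/(n(n+1))}$, hence for all large $k$ on any given domain. It
can be rewritten as
$$\sigma_k(\Omega)\,|\Omega|^{\frac1{n+1}}\le C_n\,k^{\frac1n}.$$
So the exponent of Weyl's law is correct when one normalizes by the volume.

\subsubsection*{Domains in a complete manifold}
For a domain with $|\Omega|\le|N|/2$, define the \emph{enclosing area}
$$P(\Omega)=\inf\big\{|\partial E|:\ E\text{ bounded and open},\
\Omega\subset E,\ |E|\le\tfrac34|N|\big\}.$$
The two volume conditions are void when $|N|=\infty$, for instance when $N$ is
non-compact with $\Ric\ge0$. Clearly $P(\Omega)\le|\Sigma|$. In Euclidean
space this is the quantity that underlies the minimizing hulls of~\cite{HI}.

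\begin{thm}\label{thm:ricci}
Suppose that $\Ric\ge0$ on $N$, and let $\Omega\subset N$ be a domain. If $N$
is closed, suppose also that $|\Omega|\le|N|/2$. Then
$$\sigma_k(\Omega)\le C_n\Big(\frac k{P(\Omega)}\Big)^{1/n}
\qquad\text{and}\qquad
\bar\sigma_k(\Omega)\le C_n\,k^{\frac{2n-1}{n^2}}.$$
The second bound is attained, up to a dimensional constant and for every $k$,
in the flat cylinder $\T^n\times\R$.
\end{thm}

Together with~\cite{GL}, this settles Question~\ref{q2}: the answer is positive
exactly when $N$ is not compact.

\begin{rem}
Unlike \eqref{eq:CEG}, Theorem~\ref{thm:ricci} makes an assumption on the
metric and not only on its conformal class. This is unavoidable. By
\cite[Section 1.2]{GL}, the round sphere contains domains with $\bar\sigma_2$
arbitrarily large, and each of them is isometric to a domain in $\R^{n+1}$
endowed with a complete conformally flat metric. Note also that our bounds are
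optimal only up to multiplicative constants. We do not find the best constants.
\end{rem}

\subsubsection*{Large eigenvalues}
The extremal order of growth is reached by a ball pierced with very many tiny
holes. Their total area is chosen much larger than that of the outer sphere,
but still so small that they create only about $k$ eigenvalues below the $k$-th
eigenvalue of the ball. The construction is in Section~\ref{sec:large}.
Perforation as a source of large Steklov eigenvalues is due to Girouard, Henrot
and Lagac\'e~\cite{GHL}; see also~\cite{GL,GKL}. What we add is a choice of the
area of the holes as a function of $k$, with estimates that are uniform in $k$.

\subsection{Method of proof}
As in~\cite{Kor,GNY,CEG}, we use test functions with disjoint supports. We do
not need the decomposition into annuli of~\cite{GNY}. Instead we count, one
scale at a time, the balls that carry a good test function, in the spirit
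of~\cite{Fef}. Away from at most $k$ balls of radius about $1/\sigma_k$, the
domain turns out to be locally almost full or almost empty, and this produces
an enclosing set of small area. The use of a relative isoperimetric inequality
at the scale of the wavelength goes back to Buser~\cite{Buser}. For the Steklov
problem, relative isoperimetric inequalities have been used to obtain bounds in
terms of the diameter~\cite{BBG,GW}.

\section{Statement and proof of the main theorem}\label{sec:main}

As in~\cite{CEG}, we allow a density. Let $\delta\ge0$ be a smooth function on
$\Sigma$, not identically zero, and regard $\mu=\delta\,dv_\Sigma$ as a measure
on $N$. The eigenvalues for the boundary condition
$\partial_\nu f=\sigma\delta f$ are
\begin{equation}\label{eq:minmax}
\sigma_k(\Omega,\delta)=\min_{\substack{L\subset H^1(\Omega)\\ \dim L=k}}\
\max_{0\ne f\in L}\ \frac{\int_\Omega|\nabla f|^2}{\int_\Sigma f^2\,d\mu},
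\end{equation}
and we set
$$\bar\sigma_k(\Omega,\delta)=\sigma_k(\Omega,\delta)\,\mu(\Sigma)\,
|\Sigma|^{-\frac{n-1}n}.$$
For $\delta\equiv1$ this is $\bar\sigma_k(\Omega)$.

Let $B(x,r)$ be the open ball and $V(x,r)$ its volume. We assume that there are
constants $A\ge1$ and $r_0\in(0,\infty]$ such that the following hold for all
$x\in N$ and $0<r<r_0$.

\medskip\noindent
(\textbf{H1}) $V(x,2r)\le A\,V(x,r)$.

\medskip\noindent
(\textbf{H2}) $V(x,r)\le A\,r^{n+1}$.

\medskip\noindent
(\textbf{H3}) For $B=B(x,r)$ and every open set $E\subset N$,
$$\min\{|E\cap B|,\,|B\setminus E|\}\le A\,r\,|\partial E\cap B|.$$

\noindent
Part of the theorem uses a further condition, involving a real number
$\ell\ge1$.

\medskip\noindent
(\textbf{H4}) One has $r_0=\infty$ and, for all $x\in N$ and
$0<r\le R\le\diam N$,
$$V(x,r)\le A\,(r/R)^\ell\,V(x,R).$$

\begin{exa}\label{ex}
These conditions hold in the following situations.
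\begin{enumerate}
\item If $\Ric\ge-n\kappa^2$ with $\kappa\ge0$, then (H1)--(H3) hold with
$r_0=1/\kappa$ and $A=A(n)$. The first two follow from the Bishop--Gromov
theorem. For the third, recall Buser's inequality
$$\int_B|f-f_B|\le C_ne^{C_n\kappa r}\,r\int_B|\nabla f|,$$
where $f_B$ is the mean of $f$ on $B=B(x,r)$; see~\cite{Buser} and
\cite[Section 5.6]{SC}. It extends to functions of bounded variation. Apply it
to the indicator function of $E$, whose total variation in $B$ is at most
$|\partial E\cap B|$.

\item If $\Ric\ge0$, then (H4) also holds, with $\ell=1$ and $A=A(n)$. This is
the linear volume growth of Calabi and Yau~\cite{Yau}, and we recall the
argument. We may assume that $r<D:=R/3$. Pick $y$ with $d(x,y)=D$. Then
$B(x,r)\subset B(y,D+r)\setminus B(y,D-r)$ and $B(y,D+r)\subset B(x,R)$. By
Bishop--Gromov,
$$V(x,r)\le\Big(1-\Big(\frac{D-r}{D+r}\Big)^{n+1}\Big)V(y,D+r)
\le6(n+1)\frac rR\,V(x,R).$$

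\item Let $\T=\R/\mathbb Z$ and $\ell\in\{1,\dots,n+1\}$. In the flat manifold
$$N_\ell=\T^{n+1-\ell}\times\R^\ell,$$
the volume $V(x,r)$ is comparable to $\min\{r^{n+1},r^\ell\}$. So (H1)--(H4)
hold with this $\ell$ and $A=A(n)$.

\item If $N$ is closed, or if $\Ric\ge0$ and $N$ has Euclidean volume growth,
then $V(x,r)$ is comparable to $r^{n+1}$ for $r\le\diam N$. By (1), conditions
(H1)--(H4) hold with $\ell=n+1$ and a constant $A$ depending on $N$.
\end{enumerate}
\end{exa}

The role of the isoperimetric ratio is now played by
$$J(\Omega)=\frac{|\Sigma|}{P(\Omega)}\ge1.$$

\begin{thm}\label{thm:main}
Let $N$ satisfy (H1)--(H3), and let $\Omega\subset N$ be a domain with
$|\Omega|\le|N|/2$. The following statements hold for all $k\ge2$, with a
constant $C$ depending only on $n$ and $A$.
\begin{enumerate}
\item[(a)] Either $\sigma_k(\Omega)\le C/r_0$, or
$\sigma_k(\Omega)^nP(\Omega)\le Ck$.
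\item[(b)] If (H4) holds, then $J=J(\Omega)$ is finite and, for every
density $\delta$,
$$\bar\sigma_k(\Omega,\delta)\le
C\,k^{\frac1n}\big(k^{1/\ell}/J\big)^{\frac{n-1}n}.$$
\item[(c)] If (H4) holds, then
$$\bar\sigma_k(\Omega)\le C\,k^{\frac1n}\min\Big\{J^{\frac1n},\
\big(k^{1/\ell}/J\big)^{\frac{n-1}n}\Big\}
\le C\,k^{\frac1n+\frac{n-1}{n^2\ell}}.$$
\end{enumerate}
\end{thm}

Theorem~\ref{thm:sharp} below shows that (b) and the first inequality in (c)
are optimal for all $k$, all $J>1$ and all integers $\ell$.

\medskip
In the rest of this section, $C$ stands for constants depending only on $n$ and
$A$. The open $t$-neighbourhood of a set $X$ is written $\Nb_t(X)$. An
\emph{$r$-net} of $X$ is a maximal subset $\{y_j\}\subset X$ with mutual
distances at least $r$. The balls $B(y_j,r)$ cover $X$. If $r<r_0/100$, then by
(H1) no point lies in more than $C$ of the balls $B(y_j,2r)$. Since distance
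spheres have volume zero, $|E\cap B(x,r)|$ is a continuous function of $(x,r)$
for every measurable set $E$.

\subsection{Heavy and light points}
Fix $k$ and $\delta$, and write $\sigma=\sigma_k(\Omega,\delta)>0$.

\begin{defn}
A point $x\in N$ is \emph{heavy at scale $r$} if
$$\sigma\,\mu(B(x,r))>r^{-2}\,|\Omega\cap B(x,2r)|.$$
Otherwise it is \emph{light at scale $r$}.
\end{defn}

The heavy points at a given scale form an open set. A point $x\in\Sigma$ is
light at all sufficiently small scales, because as $r\to0$ the left side is
$O(r^n)$ while the right side is comparable to $r^{n-1}$. It is heavy at all
sufficiently large scales, because as $r\to\infty$ the left side tends to
$\sigma\mu(\Sigma)$ and the right side to $0$.

\begin{lemma}\label{lem:heavy}
The points that are heavy at scale $r$ can be covered by fewer than $k$ balls
of radius $4r$.
\end{lemma}

\begin{proof}
Otherwise a $4r$-net of this set contains $k$ points $x_1,\dots,x_k$, and the
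balls $B(x_i,2r)$ are disjoint. The function
$$f_i=\max\{0,\min\{1,\,2-d(\cdot,x_i)/r\}\}$$
vanishes outside $B(x_i,2r)$, and
$$\int_\Omega|\nabla f_i|^2\le r^{-2}|\Omega\cap B(x_i,2r)|
<\sigma\mu(B(x_i,r))\le\sigma\int_\Sigma f_i^2\,d\mu.$$
So the $f_i$ span a $k$-dimensional space on which the Rayleigh quotient is
less than $\sigma$. This contradicts \eqref{eq:minmax}.
\end{proof}

\begin{lemma}\label{lem:light}
If all points of a Borel set $X$ are light at scale $r<r_0/100$, then
$$\sigma\mu(X)\le Cr^{-2}\,|\Omega\cap\Nb_{2r}(X)|.$$
\end{lemma}

\begin{proof}
Sum the inequality defining light points over an $r$-net of $X$.
\end{proof}

Let $S_r$ be the set of points of $\Sigma$ that are heavy at scale $r$ and light
at scale $r/2$.

\begin{lemma}\label{lem:scales}
Let $r<r_0/100$. There is a union $W_r$ of at most $k$ balls of radius $5r$
such that
\begin{equation}\label{eq:Sr}
\sigma\mu(S_r)\le Cr^{-2}|\Omega\cap W_r|\le Ckr^{n-1}.
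\end{equation}
Moreover, the set $H_r$ of all points of $\Sigma$ that are heavy at scale $r$
satisfies
\begin{equation}\label{eq:Hr}
\sigma\mu(H_r)\le Ckr^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:heavy}, $\Nb_r(S_r)$ lies in a union $W_r$ of at most $k$
balls of radius $5r$. Lemma~\ref{lem:light} at scale $r/2$ and (H2) give
\eqref{eq:Sr}. Each point of $\Sigma$ is light at small scales, so
$H_r\subset\bigcup_{j\ge0}S_{2^{-j}r}$. Since $n\ge2$, the corresponding bounds
\eqref{eq:Sr} form a convergent geometric series, and \eqref{eq:Hr} follows.
\end{proof}

\subsection{Enclosing the domain}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $\delta\equiv1$ and $r=K/\sigma$. The constant $K\ge4A^2$ will be fixed
below in terms of $n$ and $A$, and the constants $C$, $C_1$ that appear before
then do not depend on it. If $r\ge r_0/100$, the first alternative holds. So we
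assume that $r<r_0/100$. In this proof, heavy and light refer to the scale $r$.

\medskip
If $x$ is light, then $r|\Sigma\cap B(x,r)|\le K^{-1}|\Omega\cap B(x,2r)|$.
Hence, by (H3),
\begin{equation}\label{eq:dichotomy}
\min\{|\Omega\cap B(x,r)|,\ |B(x,r)\setminus\Omega|\}
\le\frac AK\,|\Omega\cap B(x,2r)|.
\end{equation}
By (H1), the right side is at most $V(x,r)/4$. So the continuous function
$$\theta(x)=\frac{|\Omega\cap B(x,r)|}{V(x,r)}$$
does not take the value $1/2$ at any light point.

\medskip
By Lemma~\ref{lem:heavy}, the heavy points are covered by balls $B(z_i,4r)$,
fewer than $k$ in number. The coarea formula and (H2) give
$$\int_{4r}^{5r}\sum_i\big|\{d(\cdot,z_i)=s\}\big|\,ds
\le\sum_iV(z_i,5r)\le Ckr^{n+1}.$$
We can therefore choose $s\in(4r,5r)$ so that the closed set
$Z=\bigcup_i\{d(\cdot,z_i)\le s\}$ satisfies
\begin{equation}\label{eq:Z}
|\partial Z|\le Ckr^n,\qquad|\Nb_{2r}(Z)|\le Ckr^{n+1}.
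\end{equation}
Define
$$F=\{\theta>1/2\}\setminus Z,\qquad T=\{\theta<1/2\}\setminus Z.$$
These sets are open and consist of light points, and $N$ is the disjoint union
of $F$, $T$ and $Z$. It follows that
\begin{equation}\label{eq:topology}
\partial F\subset\partial Z,\qquad\Nb_{2r}(T)\subset T\cup\Nb_{2r}(Z).
\end{equation}
For the second inclusion, note that a path starting in $T$ cannot leave $T$
without meeting $Z$.

\medskip
The minimum in \eqref{eq:dichotomy} equals $|B(x,r)\setminus\Omega|$ on $F$, and
$|\Omega\cap B(x,r)|$ on $T$. Summing over an $r$-net of $F$, and then over an
$r$-net of $T$, we get
$$|F\setminus\Omega|\le\frac{C_1}K|\Omega|,\qquad
|\Omega\cap T|\le\frac{C_1}K|\Omega\cap\Nb_{2r}(T)|.$$
Now fix $K=\max\{4A^2,2C_1\}$. By \eqref{eq:Z} and \eqref{eq:topology},
$$|\Omega\cap\Nb_{2r}(T)|\le\tfrac12|\Omega\cap\Nb_{2r}(T)|+Ckr^{n+1}.$$
Since $|\Omega|$ is finite, we conclude that
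$$|\Omega\cap\Nb_{2r}(T\cup Z)|\le Ckr^{n+1}.$$
The set $\Sigma\setminus F$ lies in $T\cup Z$. Apply Lemma~\ref{lem:light} to
its light points and \eqref{eq:Hr} to its heavy points. This gives
$\sigma|\Sigma\setminus F|\le Ckr^{n-1}$, and so
\begin{equation}\label{eq:rest}
|\Sigma\setminus F|\le Ckr^n.
\end{equation}

\medskip
Finally, let $E=\Omega\cup F$. This set is open, and it is bounded because
$F\subset\Nb_r(\Omega)$. Its volume is at most
$\frac32|\Omega|\le\frac34|N|$, and
$\partial E\subset\partial F\cup(\Sigma\setminus F)$. From \eqref{eq:Z},
\eqref{eq:topology} and \eqref{eq:rest} we obtain
$$P(\Omega)\le|\partial E|\le Ckr^n=CK^nk\,\sigma^{-n}.\qedhere$$
\end{proof}

\subsection{Summing over the scales}
The next lemma limits the part of a set that $k$ balls can capture. Its proof
adapts the passage from volume growth to isoperimetry due to Coulhon and
Saloff-Coste~\cite{CSC}.

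\begin{lemma}\label{lem:iso}
Assume (H1)--(H4). Let $E$ be a bounded open set with $|E|\le\frac34|N|$, and
let $W$ be a union of at most $k$ balls $B(x_i,r)$. Then
$$|E\cap W|\le C\,k^{1/\ell}\,r\,|\partial E|.$$
\end{lemma}

\begin{proof}
Put $R=k^{1/\ell}r$, and let $G$ be the set of $x\in E$ for which
$|E\cap B(x,R)|\le\frac34V(x,R)$. For $x\in G$, condition (H3) gives
$$|E\cap B(x,R)|\le3AR\,|\partial E\cap B(x,R)|.$$
Summing over an $R$-net of $G$, we find $|G|\le CR|\partial E|$.

\medskip
Let $x\in E\setminus G$. The ratio $|E\cap B(x,\rho)|/V(x,\rho)$ is continuous
in $\rho$ and exceeds $3/4$ at $\rho=R$. If $N$ is compact, it is at most $3/4$
for $\rho\ge\diam N$. If not, (H4) shows that it tends to $0$ as
$\rho\to\infty$, uniformly for $x\in E$. So it equals $3/4$ at some radius
$\rho=\rho(x)$ with $R<\rho\le\diam N$, and these radii are bounded. By (H3),
$$V(x,\rho)\le4A\rho\,|\partial E\cap B(x,\rho)|.$$
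If $B(x_i,r)$ meets $B(x,5\rho)$, then $B(x_i,\rho)\subset B(x,8\rho)$. By (H4)
and (H1),
$$V(x_i,r)\le A(r/\rho)^\ell V(x_i,\rho)\le A^4(r/\rho)^\ell V(x,\rho).$$
Since $\ell\ge1$, we have $k(r/\rho)^\ell=(R/\rho)^\ell\le R/\rho$. Hence
$$|W\cap B(x,5\rho)|\le A^4\frac R\rho V(x,\rho)
\le4A^5R\,|\partial E\cap B(x,\rho)|.$$
By Vitali's covering lemma, there is a disjoint family of balls $B(x,\rho(x))$
such that the balls $B(x,5\rho(x))$ cover $E\setminus G$. Summing over this
family gives $|W\cap(E\setminus G)|\le4A^5R|\partial E|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
Write $P=P(\Omega)$. Apply Lemma~\ref{lem:iso} to each set $E$ in the
definition of $P$. For every union $W$ of at most $k$ balls of radius $5r$, we
get
\begin{equation}\label{eq:capture}
|\Omega\cap W|\le Ck^{1/\ell}rP.
\end{equation}
In particular $P>0$. Let $t=(k^{1/\ell}P/k)^{1/n}$. Each point of $\Sigma$ is
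light at small scales and heavy at large ones, so $\Sigma$ is the union of the
sets $S_{2^jt}$, $j\in\mathbb Z$. We use \eqref{eq:Sr} for $j\le0$, and
\eqref{eq:Sr} together with \eqref{eq:capture} for $j>0$:
\begin{align*}
\sigma\mu(\Sigma)&\le C\sum_{j\le0}k(2^jt)^{n-1}
+C\sum_{j>0}\frac{k^{1/\ell}P}{2^jt}\\
&\le Ckt^{n-1}=Ck^{\frac1n}\big(k^{1/\ell}P\big)^{\frac{n-1}n}.
\end{align*}
Division by $|\Sigma|^{(n-1)/n}$ proves (b).

\medskip
When $r_0=\infty$, part (a) says that $\bar\sigma_k(\Omega)\le C(kJ)^{1/n}$.
With (b), this is the first inequality of (c). The second follows from
$\min\{u,v\}\le u^{(n-1)/n}v^{1/n}$, since the powers of $J$ cancel.
\end{proof}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:applications}

This section contains the upper bounds stated in the introduction. The matching
lower bounds are proved in Section~\ref{sec:large}.

\subsection{Domains in a manifold with Ricci curvature bounded below}

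\begin{thm}\label{thm:ricci2}
Let $\Omega\subset N$ be a domain with $|\Omega|\le|N|/2$.
\begin{enumerate}
\item If $\Ric\ge-n\kappa^2$ with $\kappa\ge0$, and $P(\Omega)>0$, then
$$\sigma_k(\Omega)\le C_n\kappa+C_n\big(k/P(\Omega)\big)^{1/n}.$$
\item If $\Ric\ge0$, then $P(\Omega)>0$ and, for every density $\delta$,
$$\bar\sigma_k(\Omega)\le C_nk^{\frac{2n-1}{n^2}},\qquad
\bar\sigma_k(\Omega,\delta)\le C_nk.$$
\item If $N$ is any closed manifold, or if $\Ric\ge0$ and $N$ has Euclidean
volume growth, then $\bar\sigma_k(\Omega)\le C(N)\,k^{\alpha_n}$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:main} in the situations (1), (2) and (4) of
Example~\ref{ex}. For the bound with a density, use $J\ge1$.
\end{proof}

The first two statements contain the inequalities of Theorem~\ref{thm:ricci}.

\subsection{Domains in space forms}

\begin{thm}\label{thm:spaceforms}
Every domain $\Omega$ in $\R^{n+1}$, in $\mathbb H^{n+1}$ or in a hemisphere of
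$\mathbb S^{n+1}$ satisfies
$$\sigma_k(\Omega)\le C_n\Big(\frac k{P(\Omega)}\Big)^{1/n}
\qquad\text{and}\qquad
\sigma_k(\Omega)\,|\Omega|^{\frac1{n+1}}\le C_nk^{\frac1n}.$$
\end{thm}

\begin{proof}
In Euclidean space and in the sphere, the first inequality is part of
Theorem~\ref{thm:ricci2}. In $\mathbb H^{n+1}$, Theorem~\ref{thm:main}(a) gives
it when $k\ge P(\Omega)$. Suppose then that $k<P(\Omega)$, so that
$k<|\Sigma|$. Hyperbolic domains satisfy $n|\Omega|\le|\Sigma|$, and therefore
\eqref{eq:CEG} yields
$$\sigma_k(\Omega)\le C_n\frac{|\Omega|^{\frac{n-1}{n+1}}}{|\Sigma|}
k^{\frac2{n+1}}\le C_n\Big(\frac k{|\Sigma|}\Big)^{\frac2{n+1}}
\le C_n\Big(\frac k{P(\Omega)}\Big)^{\frac1n}.$$
In all three spaces, the isoperimetric inequality gives
$|\partial E|\ge c_n|E|^{n/(n+1)}$ for bounded open sets with
$|E|\le\frac34|N|$. Thus $P(\Omega)\ge c_n|\Omega|^{n/(n+1)}$, which proves the
second inequality.
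\end{proof}

The second inequality and \eqref{eq:CEG} together give \eqref{eq:profile}. The
right side of \eqref{eq:profile} is
\begin{equation}\label{eq:rewrite}
C_n\,k^{\frac1n}\min\Big\{I^{\frac1n},\
\big(k^{1/(n+1)}/I\big)^{\frac{n-1}n}\Big\},
\end{equation}
which is at most $C_nk^{\alpha_n}$, as in the proof of
Theorem~\ref{thm:main}(c). This is the upper bound in
Theorem~\ref{thm:exponent}.

\subsection{Convex domains}
Question~\ref{q1} does have a positive answer in any class of domains on which
$J$ is bounded. Here is the simplest case.

\begin{cor}\label{cor:convex}
If $\Omega\subset\R^{n+1}$ is convex, then
$\bar\sigma_k(\Omega)\le C_nk^{1/n}$.
\end{cor}

\begin{proof}
Let $E\supset\Omega$ be bounded and open. Each outward normal ray issued from
$\Sigma$ meets $\partial E$. So the nearest-point projection onto
$\overline\Omega$, which is $1$-Lipschitz, maps $\partial E$ onto $\Sigma$.
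Hence $P(\Omega)=|\Sigma|$, and Theorem~\ref{thm:spaceforms} applies.
\end{proof}

\section{Construction of large eigenvalues}\label{sec:large}

We now work in $N_\ell=\T^{n+1-\ell}\times\R^\ell$, where
$\ell\in\{1,\dots,n+1\}$. In this section $c$ and $C$ denote positive constants
depending only on $n$.

\begin{thm}\label{thm:sharp}
For every $k\ge2$ and every $J>1$, there is a domain $\Omega\subset N_\ell$
with $J(\Omega)=J$ and
\begin{equation}\label{eq:sharp}
\bar\sigma_k(\Omega)\ge c\,k^{\frac1n}\min\Big\{J^{\frac1n},\
\big(k^{1/\ell}/J\big)^{\frac{n-1}n}\Big\}.
\end{equation}
Moreover, its boundary carries a density $\delta$ such that
\begin{equation}\label{eq:sharpdensity}
\bar\sigma_k(\Omega,\delta)\ge
c\,k^{\frac1n}\big(k^{1/\ell}/J\big)^{\frac{n-1}n}.
\end{equation}
\end{thm}

For an integer $q\ge1$, let
$$U=\T^{n+1-\ell}\times\{y\in\R^\ell:|y|<(n+2)q\},\qquad
D=\T^{n+1-\ell}\times[0,q]^\ell.$$
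The area $|\partial U|$ is comparable to $q^{\ell-1}$. The set $D\subset U$ is
at distance at least $1$ from $\partial U$, and it is tiled by $q^\ell$ unit
cubes. Divide these into small cubes of side $h$, where $1/h$ is an integer.
Let $\Omega$ be the domain obtained by removing from $U$ the closed ball of
radius $a\le h/4$ at the centre of each small cube. Then
$\Sigma=\partial U\cup\Gamma$, where $\Gamma$ is the union of the small
spheres, and
$$|\Gamma|=\varepsilon q^\ell,\qquad
\varepsilon:=|\mathbb S^n|\,a^nh^{-(n+1)}.$$
Taking $E=U$ shows that $P(\Omega)\le|\partial U|$. The projection argument of
Corollary~\ref{cor:convex}, applied to $U$, gives the reverse inequality.
Therefore
\begin{equation}\label{eq:J}
P(\Omega)=|\partial U|,\qquad
J(\Omega)=1+\frac{\varepsilon q^\ell}{|\partial U|}.
\end{equation}

\begin{lemma}\label{lem:trace}
There is a constant $C_0=C_0(n)$ with the following property. Suppose that
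$k>C_0q^\ell$, or that $q=1$ and $k\ge2$. Then there is a subspace of
$H^1(\Omega)$, of codimension less than $k$, on which
\begin{equation}\label{eq:traces}
\int_\Gamma f^2\le C(\varepsilon+a)\int_\Omega|\nabla f|^2,\qquad
\int_{\partial U}f^2\le Cq^{-1/n}\int_\Omega|\nabla f|^2.
\end{equation}
\end{lemma}

\begin{proof}
We first fill the holes, as in~\cite{RT}. Fix a bounded linear extension
operator from $H^1(\{1<|x|<2\})$ to $H^1(\{|x|<2\})$. Apply it to a function
minus its mean, and add the mean back. By the Poincar\'e inequality on the
annulus, this multiplies the Dirichlet energy by at most $C$, and that property
is invariant under scaling. Doing so around each hole, we obtain a linear
extension $f\mapsto\tilde f$ from $H^1(\Omega)$ to $H^1(U)$ with
\begin{equation}\label{eq:ext}
\int_U|\nabla\tilde f|^2\le C\int_\Omega|\nabla f|^2.
\end{equation}

Let $p$ be the centre of a hole, $\xi$ a unit vector and $\rho\in(h/4,h/2)$.
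For smooth $f$, the Cauchy--Schwarz inequality and
$\int_a^\infty t^{-n}dt\le a^{1-n}$ give
$$f(p+a\xi)^2\le2f(p+\rho\xi)^2
+2a^{1-n}\int_a^{h/2}|\nabla f(p+t\xi)|^2\,t^n\,dt.$$
Multiply by $a^n$, integrate in $\xi$, average in $\rho$ with respect to
$\rho^n\,d\rho$, and sum over the holes. By density, we obtain for all
$f\in H^1(\Omega)$
\begin{equation}\label{eq:holes}
\int_\Gamma f^2\le C\varepsilon\int_D\tilde f^{\,2}
+Ca\int_\Omega|\nabla f|^2.
\end{equation}

If $q=1$, impose the single condition $\int_U\tilde f=0$. Then
\eqref{eq:traces} follows from \eqref{eq:ext}, \eqref{eq:holes}, and the
Poincar\'e and trace inequalities on the fixed domain $U$.

\medskip
For general $q$, require first that $\tilde f$ have mean zero on each of the
$q^\ell$ unit cubes. The Poincar\'e inequality on these cubes, together with
\eqref{eq:ext} and \eqref{eq:holes}, gives the first inequality in
\eqref{eq:traces}.

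Next let $s=q^{-1/n}/4$, and let $\{x_i\}$ be an $s$-net of $\partial U$. It
has at most $C|\partial U|s^{-n}\le Cq^\ell$ points. The sets
$G_i=U\cap B(x_i,s)$ lie in $\Omega$ and have bounded overlap, and their
boundaries cover $\partial U$. Each $G_i$ is isometric to a convex Euclidean
set of diameter at most $2s$ that contains a ball $B(y_i,s/2)$. Require that
$f$ have mean zero on every $G_i$. The divergence theorem and the Poincar\'e
inequality for convex sets give
\begin{align*}
\frac s2\int_{\partial G_i}f^2
&\le\int_{\partial G_i}f^2\,\langle x-y_i,\nu\rangle\\
&=\int_{G_i}\big((n+1)f^2+2f\langle x-y_i,\nabla f\rangle\big)
\le Cs^2\int_{G_i}|\nabla f|^2.
\end{align*}
Summing over $i$ proves the second inequality in \eqref{eq:traces}. In all, we
have imposed at most $C_0q^\ell$ linear conditions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $q$ be the largest positive integer with $C_0q^\ell<k$, and let $q=1$ if
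there is none. Then $q$ is comparable to $k^{1/\ell}$. Choose $\varepsilon$ so
that \eqref{eq:J} gives $J(\Omega)=J$. We have
$$\varepsilon\le CJ/q,\qquad cJq^{\ell-1}\le|\Sigma|\le CJq^{\ell-1}.$$
With $\varepsilon$ fixed, $a$ is a constant multiple of $h^{(n+1)/n}$. So we
can take $h$ small enough that $a\le\min\{h/4,\varepsilon\}$.

\medskip
Every $k$-dimensional subspace of $H^1(\Omega)$ meets the subspace of
Lemma~\ref{lem:trace} non-trivially. By \eqref{eq:minmax},
\begin{equation}\label{eq:lower}
\sigma_k(\Omega)\ge\frac c{q^{-1/n}+\varepsilon+a}
\ge c\min\{q^{1/n},\,q/J\}.
\end{equation}
Consequently,
$$\bar\sigma_k(\Omega)^n\ge c\,Jq^{\ell-1}\min\{q,(q/J)^n\}
=c\,q^\ell\min\{J,(q/J)^{n-1}\},$$
which is \eqref{eq:sharp}.

\medskip
Now let $\delta=1$ on $\Gamma$ and $\delta=0$ on $\partial U$. The first
inequality in \eqref{eq:traces} gives
$\sigma_k(\Omega,\delta)\ge c/\varepsilon$, while
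$\mu(\Sigma)=\varepsilon q^\ell$. Hence
$$\bar\sigma_k(\Omega,\delta)^n\ge c\,q^{n\ell}(Jq^{\ell-1})^{-(n-1)}
=c\,q^\ell(q/J)^{n-1},$$
which is \eqref{eq:sharpdensity}.
\end{proof}

\begin{cor}\label{cor:large}
For every $k\ge2$, the manifold $N_\ell$ contains a domain with
$$\bar\sigma_k(\Omega)\ge c\,k^{\frac1n+\frac{n-1}{n^2\ell}}.$$
Moreover, every non-empty open subset of every Riemannian manifold of dimension
$n+1$ contains a domain with $\bar\sigma_k(\Omega)\ge c\,k^{\alpha_n}$.
\end{cor}

\begin{proof}
For the first statement, take $J=2k^{(n-1)/(n\ell)}$ in
Theorem~\ref{thm:sharp}. For the second, choose a chart in the open set in
which the metric lies between $1/2$ and $2$ times the Euclidean one. Place in
it a scaled copy of the domain just found in $N_{n+1}=\R^{n+1}$. By
\eqref{eq:minmax}, the change of metric alters $\bar\sigma_k$ by a factor
bounded in terms of $n$.
\end{proof}

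This completes the proof of Theorem~\ref{thm:exponent} and, with $\ell=1$, that
of Theorem~\ref{thm:ricci}. It also shows that the exponent in
Theorem~\ref{thm:ricci2}(3) is optimal on each of the manifolds concerned.

\begin{proof}[End of the proof of Theorem~\ref{thm:profile}]
Take $\ell=n+1$, so that $U$ is a Euclidean ball, and let $I>I_0:=I(U)$. Choose
$q$ as above. Let $\varepsilon_1$ be the value of $\varepsilon$ for which
$J(\Omega)=I/I_0$. Fix $h\le q^{-1/n}$ so small that the corresponding radius
$a_1$ is at most $h/4$. For $0<a\le a_1$ we have
$$I(\Omega)=I_0\,J(\Omega)\big(|U|/|\Omega|\big)^{\frac n{n+1}},\qquad
|U|/2\le|\Omega|\le|U|.$$
As $a$ increases from $0$ to $a_1$, the ratio $I(\Omega)$ varies continuously
from $I_0$ to a value at least $I$. Choose $a$ so that $I(\Omega)=I$. Then
$J=J(\Omega)$ is comparable to $I$. Since $a\le q^{-1/n}$, the estimate
\eqref{eq:lower} still holds, and so does \eqref{eq:sharp}. In view of
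\eqref{eq:rewrite}, this is the reverse of \eqref{eq:profile}.
\end{proof}

\begin{rem}
By \eqref{eq:profile}, a Euclidean domain that comes within a fixed factor of
the supremum in Theorem~\ref{thm:exponent} must have isoperimetric ratio
comparable to $k^{(n-1)/(n(n+1))}$, as our examples do. These examples are
simply connected, but have many boundary components. For a way to join boundary
components with little effect on the spectrum, see~\cite{FS,Hong}.
\end{rem}

\end{document}
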